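\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\input xy
\xyoption{all}
\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand\sss{\subsubsection}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\BB{\mathbb{B}}
\newcommand\kk{\Bbbk}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\frX{\mathfrak{X}}
\newcommand\frY{\mathfrak{Y}}
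\newcommand\frl{\mathfrak{l}}
\newcommand\su{\mathsf{u}}
\newcommand\sT{\mathsf{T}}
\newcommand\Bun{\mathrm{Bun}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\id{\mathrm{id}}
\newcommand\Sh{\mathit{Sh}}
\newcommand\ssupp{\mathit{ss}}
\newcommand\bub{\mathit{bub}}
\newcommand\tr{\operatorname{tr}}
\newcommand\colim{\operatorname*{colim}}
\newcommand\e{\epsilon}
\newcommand\ph{\varphi}
\newcommand\ot{\otimes}
\newcommand\bs{\backslash}
\newcommand\wt{\widetilde}
\newcommand\isom{\stackrel{\sim}{\to}}

\title{Automorphic gluing in quantum Betti Geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Verlinde formula for twisted nilpotent sheaves on moduli of bundles. The automorphic category of a smoothing of a nodal curve is the Hochschild homology of affine Hecke categories with coefficients in the automorphic category of the normalization. This holds at every quantum level, over every coefficient ring, and whether or not the nodes separate. We also show that the twisted automorphic categories are locally constant over the moduli of pointed curves.
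\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To a separating nodal degeneration of curves, Nadler and Yun \cite{NY1} attach a gluing functor between Betti automorphic categories, and they conjecture that it is an equivalence. This is an instance of the Verlinde formula proposed by Ben-Zvi and Nadler \cite{BN}, whose program also includes quantum and integral forms of the automorphic categories. We construct the gluing functor in that generality, for all nodal curves, and prove that it is an equivalence.

\subsection{First statement of the main result}\label{ss:intro}

Curves and stacks are over $\CC$. Fix a commutative ring $\kk$. A sheaf is a complex of sheaves of $\kk$-modules for the classical topology, with no finiteness condition. Categories of sheaves are regarded as presentable $\kk$-linear $\infty$-categories.

\begin{defn}
A {\em nodal degeneration} is a proper flat holomorphic family of curves $\frY\to\Delta$ over a disc, with a finite set $\Sigma$ of disjoint sections, such that:
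\begin{enumerate}
\item $\frY$ is smooth;
\item the fibers $Y_t$, for $t\ne0$, are smooth and connected;
\item the fiber $Y_0$ is a reduced nodal curve.
\end{enumerate}
\end{defn}

Let $R$ be the set of nodes of $Y_0$, and $\wt Y$ its normalization. Ordering the branches at each node, we obtain two copies $R_-,R_+\subset\wt Y$ of $R$.

Fix a connected reductive group $G$ and a Borel subgroup $B$, with unipotent radical $N$ and $H=B/N$. A {\em level} is a map $\kappa:\BB G\to K(\kk^\times,4)$, so levels are classified by $H^4(\BB G,\kk^\times)$; compare \cite{GL}. For simple simply-connected $G$, a level is a quantum parameter $q\in\kk^\times$.

For a smooth pointed curve $(Y,\Sigma)$, let $\Bun_{G,N}(Y,\Sigma)$ classify $G$-bundles with $N$-reductions along $\Sigma$. Integrating $\kappa$ over $Y$ gives a $\kk^\times$-gerbe on this stack. Let $\cA_\kappa(Y,\Sigma)$ be the category of sheaves twisted by this gerbe whose singular support is nilpotent.

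Integrating $\kappa$ over a circle gives a multiplicative gerbe on $G(\!(z)\!)$. Let $\mathbf I^\circ$ be the pro-unipotent radical of the Iwahori subgroup, and $\cH_\kappa$ the convolution category of twisted sheaves on $\mathbf I^\circ\bs G(\!(z)\!)/\mathbf I^\circ$ that are locally constant along $H\times H$-orbits. It acts on $\cA_\kappa(Y,\Sigma)$ on the right at each marked point. There is a monoidal equivalence $\sigma:\cH_\kappa\simeq\cH_\kappa^{op}$ comparing the actions at $0,\infty\in\PP^1$ (Proposition \ref{p:Hecke}). We use it to turn the actions at $R_+$ into left actions.

\begin{theorem}[See Theorem \ref{th:main}]\label{th:intro}
For every $G$, $\kk$ and $\kappa$, every nodal degeneration, and every $\beta>0$ in $\Delta$, the left adjoint of nearby cycles induces an equivalence of $\cH_\kappa^{\ot\Sigma}$-modules
\begin{equation*}
\alpha_\beta:\ \cA_\kappa(\wt Y,\Sigma\cup R_-\cup R_+)\ot_{\cH_\kappa^{\ot R}\ot(\cH_\kappa^{\ot R})^{op}}\cH_\kappa^{\ot R}\ \isom\ \cA_\kappa(Y_\beta,\Sigma).
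\end{equation*}
\end{theorem}

Suppose $\wt Y=Y_-\sqcup Y_+$ with $R_\pm\subset Y_\pm$, and $\Sigma=\varnothing$. Then the source is $\cA_\kappa(Y_-,R)\ot_{\cH_\kappa^{\ot R}}\cA_\kappa(Y_+,R)$. If also $\kk=\CC$ and $\kappa$ is trivial, then $\alpha_\beta$ is the functor of \cite[Theorem 1.1.3]{NY1}. So the theorem, with Theorem \ref{th:introlc} below, contains \cite[Conjecture 1.4.6]{NY1} as a special case.

There are four steps in the proof.
\begin{itemize}
\item We write a family of curves as a fixed bordered surface closed up by varying necks and discs, called {\em caps}. The moduli of bundles becomes a double quotient of a fixed Banach loop group (\S\ref{s:plumb}).
\item We bound the speed at which a nilpotent sheaf moves when a cap varies. The bound involves only the Higgs field on that cap, and is uniform over all bundles (\S\ref{s:cone}).
\item Because of this uniformity, the singular support conditions can be tested by convolution on the loop group. Conditions imposed at disjoint caps therefore commute, which gives a base change theorem (\S\ref{s:bc}).
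\item We show that nearby cycles are conservative (\S\ref{s:lc}), and conclude by descent along the bubbling diagram (\S\ref{s:bar}).
\end{itemize}

\subsection{Local constancy and cutting}

The base change theorem also applies to smooth families. For a family of curves over $S$, we write $\cA_\kappa(S)$ for the category of twisted sheaves on the relative moduli of bundles with singular support in the universal nilpotent cone (see \S\ref{ss:nilp}).

\begin{theorem}[See Theorem \ref{th:lc}]\label{th:introlc}
For a family of smooth connected pointed curves over a contractible manifold $S$, and any $s\in S$, restriction $\cA_\kappa(S)\to\cA_\kappa(Y_s,\Sigma)$ is an equivalence.
\end{theorem}

\begin{cor}
Let $\kk$ and $\kappa$ be arbitrary.
\begin{enumerate}
\item The mapping class group of a stable pointed curve acts on $\cA_\kappa(Y,\Sigma)$.
\item The formula of Theorem \ref{th:intro} computes $\cA_\kappa(Y,\Sigma)$ from the surface obtained by cutting $Y\setminus\Sigma$ along any finite set $R$ of disjoint circles. In particular, for stable $(Y,\Sigma)$ it is determined by $\cA_\kappa(\PP^1,\{0,1,\infty\})$ with its Hecke actions.
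\item For a curve $E$ of genus one, $\cA_\kappa(E)$ is the cocenter $\cH_\kappa\ot_{\cH_\kappa\ot\cH_\kappa^{op}}\cH_\kappa$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{th:introlc} the categories form a local system on the moduli stack, which gives (1). For (2), join $Y$ by a path to a fiber of a degeneration pinching the circles. For (3), degenerate to an irreducible nodal cubic; its normalization gives the regular bimodule by Proposition \ref{p:Hecke}.
\end{proof}

\subsection{Related work and further directions}

We take from Nadler--Yun the universal nilpotent cone \cite{NY1,NY2}, the cosimplicial bubbling, and the description of Hecke actions by bubbling; \S\ref{ss:Hecke} adapts their arguments to the twisted setting. They also suggested that the gluing conjecture should follow from a base change identity. The use of twisted curves for degenerating bundles goes back to Solis \cite{So}. For trivial level, spectral gluing is proved in \cite{BN2}, and the genus one statement was announced in \cite{LNY}.

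For untwisted sheaves on unmarked curves, with coefficients in an algebraically closed field of characteristic zero, Theorem \ref{th:introlc} is due to F\ae rgeman and Kj\ae rsgaard \cite{FK}. See also \cite{NS} for microsheaves on stable Higgs bundles. The proof in \cite{FK} uses Whittaker coefficients and a projector built from spherical Hecke operators. These operators are not available at a general level, and we use neither tool.

Twisted nilpotent sheaves are studied in \cite{Bo,Pa}, and Bogdanova \cite{Bo} constructs a quantum Betti Langlands functor. Our results concern the automorphic side only. It remains to compare them with the gluing of factorization homology under that functor.

\section{Bundles on plumbed curves}\label{s:plumb}

In this section we fix a class of families of curves, uniformize their moduli of bundles, and define the gerbe attached to a level.

\subsection{Plumbing families}

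\sss{The twisting type}\label{sss:type}
Fix a maximal torus $T\subset B$, a coweight $\lambda$ and an integer $k>0$, such that $\lambda/k$ is interior to the fundamental alcove and $\eta=\lambda|_{\mu_k}$ has centralizer $T$. In the families below, nodes have ordered branches and are twisted: they have the form $[\{uv=0\}/\mu_k]$, with $\zeta\cdot(u,v)=(\zeta u,\zeta^{-1}v)$. Bundles have type $\eta$ at the nodes and carry $N$-reductions at the marked points.

We use the dictionary of \cite[\S3]{NY1}. A smooth twisted point of type $\pm\eta$ amounts to a $B$-reduction on the coarse curve, and a rigidified one to an $N$-reduction. So for an equisingular family, the moduli of bundles is a torus torsor over the stack $\Bun_{G,B}$ of the pointed coarse normalization.

\sss{Caps}
For $t\in\CC$ with $|t|<1/100$, there are two kinds of {\em caps}, each with a model bundle.

The {\em neck} is $[\{uv=t,\ |u|,|v|\le1\}/\mu_k]$. Its boundary circles have coordinates $z=u^k$ and $z=v^k$. Its model bundle is the trivial one, with $\mu_k$ acting through $\eta$. We trivialize it along the boundary by $u^\lambda$ and $v^{-\lambda}$.

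The {\em disc} is the region of the $w$-plane bounded by the ellipse $w=z+t/z$, $|z|=1$, with the trivial bundle. Functions on the two caps have the respective expansions
\begin{equation}\label{exp}
f_0+\sum_{m>0}(f_m^+u^m+f_m^-v^m),\qquad f_0+\sum_{m>0}f_m(z^m+t^mz^{-m}).
\end{equation}

Fix a smooth nondecreasing function $\e:\RR\to[0,1]$ which is $0$ for $s\le0$, is $e^{-1/s}$ for small $s>0$, and is $1$ for $s\ge1$.

\begin{defn}
Let $S\subset\RR^d$ be a product of open intervals. Let $\Omega$ be a compact Riemann surface with analytically parametrized boundary, no closed component, and interior marked points $\Sigma$. A {\em plumbing family} over $S$ is obtained by closing up $\Omega$ with caps whose parameters $t_i$ are smooth functions on $S$. For a neck we require $t_i=c_i\e_i$, where $c_i$ is nowhere zero and $\e_i$ is one of the functions $0,1,\e(s_1),\ldots,\e(s_d)$. The phase of $c_i$ is part of the data.

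A family over a manifold is {\em admissible} if it is locally a plumbing family. We write $\cY\to S$ for its relative moduli of bundles.
\end{defn}

A disc with $t_i\equiv0$ is called {\em idle}. We may cut idle discs out of $\Omega$ without changing the family.

\sss{Versality}\label{sss:versal}
Given a twisted pointed curve, cut out a neck at each node and sufficiently many small discs elsewhere. Letting all parameters vary gives a versal deformation. Indeed, the necks smooth the nodes, and the discs give Schiffer variations. These span the equisingular deformations, since a quadratic differential is determined by its values at enough points. Thus any holomorphic family is locally obtained by plumbing with holomorphic parameters. If a node has equation $uv=y$, its parameter is $y$ times a unit.

\subsection{Uniformization}

\sss{The loop group}\label{sss:unif}
Fix a plumbing family. Let $L$ be the Banach Lie group of maps $\partial\Omega\to G$ with absolutely convergent Fourier series, and $\frl$ its Lie algebra. Let $\Gamma\subset L$ consist of the maps that extend holomorphically to $\Omega$ with values in $N$ along $\Sigma$. Let $\Gamma'_s\subset L$ consist of those that extend to automorphisms of the model bundles on the caps.

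Every bundle is isomorphic to the trivial one on $\Omega$ and to the model ones on the caps. Gluing along $g\in L$ gives a map $\su:L\times S\to\cY$, and the usual presentation (compare \cite[\S8.11]{PS})
\begin{equation*}
\cY\simeq\Gamma\bs(L\times S)/\Gamma'.
\end{equation*}

By \eqref{exp}, the Lie algebras of the $\Gamma'_s$ form a Banach subbundle of $\frl\times S$. Each $\Gamma'_s$ is generated by exponentials and by coweights evaluated on the coordinates $u^k$ of the smooth necks. These extend to nearby $s$, so $\Gamma'\to S$ is a submersion.

The operator $\mathrm{Lie}\,\Gamma\oplus\mathrm{Lie}\,\Gamma'_s\to\frl$ at $(g,s)$ is the tangent complex of $\cY_s$. It is Fredholm and norm continuous in $(g,s)$. Hence, locally, a finite-dimensional slice $Z\subset L$ gives a chart $Z\times S\to\cY$. By the implicit function theorem, $\su$ lifts locally to a smooth retraction onto this chart.

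\sss{Covectors}
Fix an embedding $G\subset GL_n$ taking $B$ to upper triangular matrices, and identify $\mathfrak g^*$ with $\mathfrak g$ by the trace form. At $(g,s)$, a covector of $\cY$ is a pair $\xi=(\ph,\tau)$. Here $\ph$ is a Higgs field, and $\tau=(\tau_1,\ldots,\tau_d)$ is the restriction of $\xi$ to $\{g\}\times S$. Writing $\ph$ in the frame of the caps, the value of $\xi$ on the tangent vector $ga$, for $a\in\frl$, is
\begin{equation*}
\langle\ph,a\rangle=\mathrm{Re}\,\frac1{2\pi i}\oint\tr(\ph a).
\end{equation*}

For a set $J$ of caps, let $K_J\subset\frl$ consist of the loops supported on their boundary circles whose Fourier coefficients satisfy $|a_m|\le(1+|m|)^{-2}$. This set is compact and convex, and $[K_J,K_J]$ lies in a multiple of it. Put
\begin{equation*}
\|\ph\|_J=\max_{a\in K_J}\langle\ph,a\rangle.
\end{equation*}
The $m$th Fourier coefficient of $\ph$ on these circles is at most $C(1+|m|)^2\|\ph\|_J$. Write $\ph=f\,du/u$ on a neck in $J$, and $\ph=f\,dw$ on a disc in $J$. Then \eqref{exp} gives
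\begin{equation}\label{sup}
\begin{aligned}
&\text{neck:}&&|f_0|\le C\|\ph\|_J,\quad |f-f_0|\le C(|u|+|v|)\|\ph\|_J&&\text{for }|u|,|v|\le\tfrac12,\\
&\text{disc:}&&|f|\le C\|\ph\|_J&&\text{for }\tfrac14\le|z|\le\tfrac34,
\end{aligned}
\end{equation}
with $C$ independent of $g$ and $s$.

\subsection{The gerbe of a level}\label{ss:gerbe}

In an admissible family, replace each node by the circle
\begin{equation*}
\{(\arg u,\arg v):\arg u+\arg v=\arg c_i\}/\mu_k.
\end{equation*}
The result is a locally trivial family of closed oriented surfaces, which maps to the family of twisted curves. We pull the universal bundle back to it and integrate $\kappa$ along the fibers. This gives a $\kk^\times$-gerbe on $\cY$, compatible with base change, which for smooth curves is the gerbe of \S\ref{ss:intro}. From now on sheaves are twisted by it, and we drop $\kappa$ from the notation.

\section{Estimates on the universal nilpotent cone}\label{s:cone}

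We now define the automorphic category of an admissible family. The aim of the section is the bound on singular support in Proposition \ref{p:est}.

\subsection{Nilpotent sheaves}\label{ss:nilp}

\begin{defn}
For an admissible family over $S$, let $\cA(S)\subset\Sh(\cY)$ be the full subcategory of $\cF$ such that every $\xi\in\ssupp(\cF)$ has nilpotent Higgs field $\ph$, and $\ph=0$ implies $\xi=0$.
\end{defn}

The second condition says that $\cF$ is non-characteristic over $S$. By \cite[Proposition 5.4.13]{KS}, restriction to submanifolds of $S$ preserves both conditions. For the inclusion $i$ of a coordinate subspace of codimension $c$, we have $i^!\cF\simeq i^*\cF[-c]$.

\sss{The universal cone}
For a family of smooth pointed curves, Nadler and Yun define a subset $\wt\cN\subset T^*\Bun_{G,B}$. A covector belongs to it if, for some $B$-reduction of the bundle over the whole curve, it kills all first order deformations of the pointed curve, the $B$-bundle and the flags that preserve the relative positions at the marked points. They prove that $\wt\cN$ is a closed conic Lagrangian, that it maps bijectively to the relative nilpotent cone, and that it commutes with base change \cite[Theorem 4.3.7, Proposition 4.3.9]{NY1}, \cite{NY2}. In particular it is non-characteristic over $S$. For an equisingular family we pull it back to $\cY$ along the torsor of \S\ref{sss:type}.

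The next lemma is a variant of uniqueness statements in \cite{FK,NY2} that does not assume constructibility.

\begin{lemma}\label{l:equi}
For an equisingular family, $\cA(S)=\Sh_{\wt\cN}(\cY)$. If the family is locally trivial and $S$ is contractible, restriction to any fiber is an equivalence.
\end{lemma}

\begin{proof}
One inclusion is clear. Let $\cF\in\cA(S)$. The residues of a nilpotent field have no Cartan component, so $\cF$ is locally constant along the fibers of the torsor. Hence $\ssupp(\cF)$ is pulled back from a closed subset $\Lambda\subset T^*\Bun_{G,B}$.

Write $\xi\in\Lambda$ as $\xi_0+\zeta$, with $\xi_0\in\wt\cN$ and $\zeta\in T_s^*S$. Choose a $B$-reduction for which $\ph$ takes values in the nilpotent radical. Conjugating by a regular dominant coweight gives a family of Higgs bundles over $\CC$ which is isomorphic to the given one over $\CC^\times$, and has zero Higgs field at $0$. The flags extend over $0$ because $G/B$ is proper. Along this family $\xi_0$ tends to zero, since $\wt\cN$ is closed, conic and non-characteristic. So $\zeta\in\Lambda$, and therefore $\zeta=0$.

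For a trivial family, $\wt\cN$ is the product of the nilpotent cone with the zero section of $T^*S$. This gives the last assertion.
\end{proof}

\subsection{The one-form of a nilpotent field}

Let $f$ be a holomorphic function of one variable whose values are nilpotent $n\times n$ matrices. Locally there is an invertible holomorphic $b$ with $b^{-1}fb$ strictly upper triangular. Define a holomorphic one-form by
\begin{equation*}
\theta(f)=\tr(f\,db\,b^{-1}).
\end{equation*}
Near a general point we can also write $f=g\nu g^{-1}$ with $\nu$ constant. Then $\tr(f\,dg\,g^{-1})$ is the pullback under $f$ of the Liouville form of the orbit of $\nu$. It differs from $\theta(f)$ by the pullback of the same form under $b^{-1}fb$. This pullback vanishes, since the orbit meets the strictly upper triangular matrices in a conic isotropic subvariety \cite[Theorem 3.3.7]{CG}. Hence
\begin{equation}\label{theta}
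\theta(f)=\tr(f\,dg\,g^{-1}),
\end{equation}
and $\theta(f)$ does not depend on $b$. The frame $b$ may vary arbitrarily fast while $f$ stays bounded, but we still have the following bound.

\begin{lemma}\label{l:theta}
Suppose $|f|\le1$ and $|f-f_0|\le\delta\le1$ on the unit disc, for a constant matrix $f_0$. Write $\theta(f)=p(z)dz$. Then $|p(0)|\le C\delta^{1/(2n+2)}$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
For $r\ge2$, let $A:\CC^n\to(\CC^n)^n$ be the map $x\mapsto(r^jf^jx)_{0\le j<n}$, and put $h=A^*A\ge1$. Since $f^n=0$, the operator norm of $f$ for the metric $h$ is at most $1/r$. Write $\partial=\partial_z$ and set
\begin{equation*}
p_r=\tr(fh^{-1}\partial h)=\tr(fh^{-1}A^*\partial A).
\end{equation*}

We first check that $p_r\to-p$ at a general point as $r\to\infty$. Put $\wt h=g^*hg=\sum_jr^{2j}\nu^{*j}g^*g\nu^j$. By \eqref{theta}, $p_r=\tr(\nu\wt h^{-1}\partial\wt h)-p$. For the metric $\wt h$, the operator $\wt h^{-1}\partial\wt h$ has norm at most $|\partial g\,g^{-1}|$, and $\nu$ has norm at most $1/r$. The claim follows.

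Next we bound the variation of $p_r$. Let $\Pi=Ah^{-1}A^*$, and $\beta=(1-\Pi)(\partial A)h^{-1/2}$. Let $D$ act by $j$ on the $j$th summand of $(\CC^n)^n$, so that $r\partial_rA=DA$. Differentiating gives
\begin{equation*}
r\partial_rp_r=2\tr\big((h^{1/2}fh^{-1/2})(h^{-1/2}A^*)D\beta\big),\qquad
\partial\bar\partial\log\det h=\tr(\beta^*\beta).
\end{equation*}
The first identity shows $|\partial_rp_r|\le Cr^{-2}|\beta|$. We have $0\le\log\det h\le C\log r$. Integrating the second identity against a cutoff function therefore gives $\|\beta\|^2\le C\log r$, where $\|\cdot\|$ is the $L^2$-norm on $|z|\le1/2$. Hence
\begin{equation*}
\|p+p_r\|\le C\int_r^\infty x^{-2}\sqrt{\log x}\,dx\le Cr^{-1/2}.
\end{equation*}
On the other hand $\|p_r\|\le Cr^n\delta$, by Cauchy's estimate for $\partial f$. Take $r=2\delta^{-1/(n+1)}$ and apply the mean value inequality to $p$.
\end{proof}

\subsection{The uniform estimate}

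\begin{prop}\label{p:est}
Fix a plumbing family over $S$. Let $J(i)$ be the set of caps whose parameter depends on $s_i$. For each compact $S'\subset S$ there is a constant $C>0$ with the following property. For $U\subset S$ open and $\cF\in\cA(U)$, every $(\ph,\tau)\in\ssupp(\cF)$, at every point of $L\times(U\cap S')$, satisfies
\begin{equation}\label{est}
|\tau_i|\le C\|\ph\|_{J(i)},\qquad i=1,\ldots,d.
\end{equation}
\end{prop}

\begin{proof}
Away from the coordinate hyperplanes the family is equisingular, so $\xi=(\ph,\tau)$ lies in $\wt\cN$. To first order, varying $s_i$ with $g$ fixed amounts to cutting each cap in $J(i)$ along a circle, and regluing by a vector field $V$ lifted trivially to the model bundle. Write $\dot t=\partial t/\partial s_i$. For a disc we use $|z|=1/2$ and $V=\dot tz^{-1}\partial_w$. For a neck with $t\neq0$ we use $|u|=|t|^{1/2}$ and $V=(\dot t/t)u\partial_u$.

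Near each circle choose a frame $b$ adapted to the $B$-reduction attached to $\xi$. If we lift $V$ so as to preserve $b$, we get a deformation of the $B$-bundle which $\xi$ kills. The two lifts differ by $V(b)b^{-1}$. So up to a constant, a disc contributes at most $|\dot t\oint z^{-1}\theta(f)|$ to $|\tau_i|$, and a neck at most $|(\dot t/t)\oint\theta(f)|$.

By \eqref{sup} and Lemma \ref{l:theta}, the first is at most $C|\dot t|\,\|\ph\|_{J(i)}$. For the second, apply the lemma on unit discs in the coordinate $\log u$ centered on the circle. There $|f-f_0|\le C|t|^{1/2}\|\ph\|_{J(i)}$, so the contribution is at most
\begin{equation*}
C\,|\dot t/t|\,|t|^{1/(4n+4)}\,\|\ph\|_{J(i)}.
\end{equation*}
The coefficient is bounded on compact subsets of $S$, by the choice of $\e$.

Finally, in a chart $Z\times S$, let $\Lambda$ be the set of covectors with $\ph$ nilpotent that satisfy \eqref{est}. It is closed, conic, non-characteristic over $S$, and convex in $\tau$. Lemma \ref{l:half} extends the inclusion $\ssupp(\cF)\subset\Lambda$ across the coordinate hyperplanes, one at a time.
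\end{proof}

Thus $\cA(S)$ is cut out by a closed singular support condition. It is presentable and closed under limits and colimits. Restriction to a coordinate subspace preserves limits and colimits, since it agrees with $i^!$ up to shift.

\begin{cor}\label{c:ext}
Consider an admissible family over $S=I\times S''$, where $I$ is an open interval containing $0$. Suppose its parameters depend on $s_1\in I$ only through $\e(s_1)$. Then restriction from $S$ to $\{s_1>0\}$ is an equivalence of automorphic categories. Under it, restriction to $\{s_1=0\}$ becomes nearby cycles.
\end{cor}

\begin{proof}
Let $j$ be the inclusion of $\{s_1>0\}$, and $\varrho$ the retraction $s_1\mapsto\max(s_1,0)$. An object $\cF\in\cA(S)$ has $\tau_1=0$ over $s_1<0$, where no cap depends on $s_1$. So $\cF\simeq\varrho^*j_*j^*\cF$ by Lemma \ref{l:half}.

Conversely, let $\cF_+\in\cA(\{s_1>0\})$. Near $s_1=0$ we have $\ssupp(\cF_+)\subset\Lambda$, with $\Lambda$ as above. By \cite[Theorem 6.3.1]{KS}, the cone of $j_!\cF_+\to j_*\cF_+$ has singular support in $\Lambda+\RR\,ds_1$. Hence $\varrho^*j_*\cF_+$ has singular support in $\Lambda$ over $s_1<0$. By Lemma \ref{l:half} it does so everywhere.
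\end{proof}

\section{Base change}\label{s:bc}

Call a plumbing family over $S=S_0\times S_1$ {\em split} if its caps fall into two sets $J_0,J_1$, where the parameters in $J_j$ depend only on $S_j$. This section proves the following result.

\subsection{Statement}

\begin{theorem}\label{th:bc}
For a split family and points $x_j\in S_j$, consider the square of restrictions
\begin{equation*}
\xymatrix{\cA(S_0\times S_1)\ar[r]\ar[d]&\cA(S_0\times\{x_1\})\ar[d]\\
\cA(\{x_0\}\times S_1)\ar[r]&\cA(\{(x_0,x_1)\})}
\end{equation*}
The left adjoints of the horizontal functors commute with the vertical functors, through the base change map.
\end{theorem}

We may assume that each $J_j$ contains an idle disc in every component of $\Omega$. Then a Higgs field is zero, or nilpotent, as soon as it is so on the idle discs of $J_j$. Write $L=L_0\times L_1$, and let $\frl_j$, $\Gamma_j'$, $K_j$ and $\|\cdot\|_j$ refer to $J_j$. Let $d_j=\dim S_j$. We regard $L_j\times S_j$ as an open subset of the group $L_j\times\RR^{d_j}$.

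\subsection{Testing singular support by convolution}

\sss{Tests}\label{sss:tests}
Fix $j$. Let $U$ be a relatively compact open subset of $S_j$, and $U'$ a compact neighborhood of its closure. We consider compact convex sets $Q=Q_0+\delta K_j\subset\frl_j\oplus\RR^{d_j}$ of two kinds.
\begin{enumerate}
\item[(a)] $Q_0$ is the convex hull of finitely many Laurent polynomials on the boundary of an idle disc, such that $\max_{Q_0}\langle\ph,\cdot\rangle\ge0$ for every nilpotent field $\ph$ on that disc. Here $\delta>0$ is arbitrary.
\item[(b)] $Q_0$ is a single vector $\pm\partial/\partial s_i\in\RR^{d_j}$, and $\delta=2C$. Here $C$ is the constant of Proposition \ref{p:est} for $U'$; by its proof, $C$ depends only on the caps in $J_j$.
\end{enumerate}
In both cases, a covector $\xi$ with $\ph$ nilpotent and $|\tau_i|\le C\|\ph\|_j$ satisfies
\begin{equation}\label{margin}
\max_{a\in Q}\langle\xi,a\rangle\ge\tfrac\delta2\|\ph\|_j.
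\end{equation}

A {\em $j$-test} is such a pair $(U,Q)$ together with a number $r>0$ that is small in the following sense. First, translating $U$ by the $\RR^{d_j}$-component of $[0,r]Q$ keeps it in $U'$. Second, the left trivialized differential of the exponential satisfies
\begin{equation}\label{dexp}
d\exp_{\rho a}(a')-a'\in\tfrac\delta8K_j\qquad\text{for }0\le\rho\le r,\ a\in Q,\ a'\in Q\cup\delta K_j.
\end{equation}
Both hold for all small $r$, because $[K_j,K_j]$ lies in a multiple of $K_j$.

A test defines an operator $\sT=p_!\mu^*$ from sheaves on $L_j\times S_j$ to sheaves on $L_j\times U$. Here
\begin{equation*}
p,\mu:(L_j\times U)\times[0,r)\times Q\to L_j\times S_j,\qquad p(m,\rho,a)=m,\quad\mu(m,\rho,a)=m\exp(\rho a).
\end{equation*}
The two pullbacks of a gerbe are identified by contracting to $\rho=0$. The same formula defines $\sT$ on the product of $L_j\times S_j$ with any space.

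The map $\mu$ is locally a projection with convex fiber, up to a homeomorphism. The functor $p_!$ is the fiber of the restriction map between the pushforwards along $[0,r]\times Q$ and $\{r\}\times Q$. So by Lemma \ref{l:convex}, $\sT$ preserves limits and colimits, and commutes with pullback and pushforward in the additional factor.

\begin{prop}\label{p:tests}
Let $\cF\in\Sh(\cY)$.
\begin{enumerate}
\item Suppose the restriction of $\cF$ to each slice parallel to $S_j$ lies in the automorphic category of that slice. Then $\sT\su^*\cF=0$ for every $j$-test.
\item Suppose $\sT\su^*\cF=0$ for every $j$-test. Then every $(\ph,\tau)\in\ssupp(\cF)$ has $\ph$ nilpotent, and $\ph=0$ implies that $\tau$ vanishes along $S_j$.
\end{enumerate}
In particular, $\cF\in\cA(S)$ if and only if $\su^*\cF$ is killed by all $0$-tests and $1$-tests.
\end{prop}

\begin{proof}
(1) The sheaf $\cF$ is the limit of its bounded below truncations. Since $\sT\su^*$ preserves limits, $\sT\su^*\cF$ is also a limit of bounded below sheaves. So it suffices to show that its stalk at each point $m$ vanishes. This stalk depends only on the slice through $m$, so we may assume $S=S_j$.

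The points $m\exp(\rho a)$, for $0\le\rho\le r$ and $a\in Q$, form a compact set. The Higgs fields at these points are the annihilators of the images of a continuous family of Fredholm operators. Those of norm one in $\frl^*$ therefore form a compact set, on which $\|\cdot\|_j$ is positive. Write $K_j=K'+K''$, where $K'$ consists of the Fourier modes of degree at most $M$, and $K''$ of the others. For $M$ large, $Q_0$ involves only modes of degree at most $M$, and all these Higgs fields satisfy
\begin{equation}\label{tail}
\max_{K''}\langle\ph,\cdot\rangle\le\tfrac18\|\ph\|_j.
\end{equation}

Let $W$ be the direct sum of $\RR$, the span of $K'$, and $\RR^{d_j}$. Put $Q'=Q_0+\delta K'$, and let $\gamma\subset W$ be the cone over $\{1\}\times Q'$. Define, near $\gamma\cap\{\rho\le r\}$,
\begin{equation*}
h:W\times\delta K''\to\cY,\qquad h_b(\rho,w)=\su(m\exp(w+\rho b)).
\end{equation*}
Each $h_b$ is a submersion along $\gamma\cap\{\rho\le r\}$. Indeed, a covector killing its differential has $\max_{K'}\langle\ph,\cdot\rangle\le\frac18\|\ph\|_j$ by \eqref{dexp}. Then $\ph=0$ by \eqref{tail}, and so $\tau=0$ as well.

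Now let $\xi\in\ssupp(\cF)$ be nonzero, so that $\ph\ne0$. By \eqref{margin}, \eqref{tail} and \eqref{dexp},
\begin{equation*}
\max_{a'\in Q'}\langle h_b^*\xi,(1,a')\rangle\ge\big(\tfrac12-\tfrac14-\tfrac18\big)\delta\|\ph\|_j>0.
\end{equation*}
Let $\cG$ be the pushforward of $h^*\cF$ along $\delta K''$. By Lemma \ref{l:param}, every nonzero covector of $\ssupp(\cG)$ over $\gamma\cap\{\rho\le r\}$ is positive somewhere on $\gamma$. Lemma \ref{l:cone}(1) gives $\Gamma_c(\gamma\cap\{\rho<r\},\cG)=0$. This is the required stalk, since the map $[0,r)\times Q'\to\gamma$ only collapses the convex set $\{0\}\times Q'$.

(2) Fix $(U,Q)$, and a chart $Z\times S$ through a point over $U$. Pull $\cF$ back by $(m,\rho,a)\mapsto\su(m\exp(\rho a))$, for $m$ in the chart and $\rho$ small, and push forward along $Q$. We get a sheaf $\cG$ which restricts to $\cF$ at $\rho=0$. By Lemma \ref{l:param}, its covectors at $\rho=0$ have the form $\xi+\langle\xi,a\rangle d\rho$, with $a\in Q$. By hypothesis $\Gamma_c(\{m\}\times[0,r),\cG)=0$ for all small $r$. So Lemma \ref{l:cone}(2) gives
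\begin{equation*}
\max_{a\in Q}\langle\xi,a\rangle\ge0\qquad\text{for all }\xi\in\ssupp(\cF).
\end{equation*}
For tests of kind (b), this says $|\tau_i|\le2C\|\ph\|_j$.

Suppose $\ph$ is not nilpotent. Then on some idle disc of $J_j$, an invariant polynomial of $\ph$ has a nonzero Taylor coefficient. So a finite jet of $\ph$ has a conic neighborhood containing no jet of a nilpotent field. We may take this neighborhood to be cut out by finitely many inequalities $\langle\cdot,a_l\rangle<0$, with the $a_l$ Laurent polynomials. Their convex hull $Q_0$ is as in (a). For small $\delta$, the covector $\xi$ is negative on all of $Q$, a contradiction.
\end{proof}

\subsection{Proof of base change}

\sss{A projector}
Put $\mathcal Z=(L_1\times S_1)/\Gamma_1'$. For a space $X$ and a gerbe on $X\times\mathcal Z$, let $\cD(X)\subset\Sh(X\times\mathcal Z)$ consist of the sheaves whose pullback to $X\times L_1\times S_1$ is killed by all $1$-tests.

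The face maps in the \v Cech nerve of $L_1\times S_1\to\mathcal Z$ are submersions. By Lemma \ref{l:convex}(1), this pullback preserves limits and commutes with pushforward in $X$. It follows from \S\ref{sss:tests} that $\cD(X)$ is presentable and closed under limits and colimits, and that these subcategories are preserved by $f^*$ and $f_*$ for every $f:X'\to X$. Let $P_X$ be the localization onto $\cD(X)$. It has three properties.
\begin{enumerate}
\item[(i)] {\em It commutes with $f^*$.} Indeed, $f^*$ preserves $\cD$. It also preserves the left orthogonal of $\cD$, because $f_*$ preserves $\cD$.
\item[(ii)] {\em It commutes with left translation on $\mathcal Z$ by any map $X\to L_1$.} Indeed, the tests use only right translations.
\item[(iii)] {\em It commutes with pushforward along $X\times V\to X$, for $V$ compact and convex.} Indeed, under Lemma \ref{l:convex}(2), $\cD(X\times V)$ is the category of sheaves on $V$ with values in $\cD(X)$. So $P_{X\times V}=\id\ot P_X$, while the pushforward is $\Gamma(V,-)\ot\id$.
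\end{enumerate}

The stack $\cY$ is the quotient of $(L_0\times S_0)\times\mathcal Z$ by $\Gamma\times\Gamma_0'$. The terms of the corresponding nerve have the form $X\times\mathcal Z$, and its maps are composites of maps as in (i) and (ii). Hence the $P_X$ descend to a localization $P$ of $\Sh(\cY)$ onto the sheaves killed by the $1$-tests. By (i), $P$ commutes with restriction to $x_0\in S_0$.

The operator $\sT$ of a $0$-test acts on the factor $X=L_0\times S_0$ by pullbacks and by pushforwards along compact convex sets. By (i) and (iii) it commutes with $P_X$. So $P$ {\em preserves the sheaves killed by the $0$-tests}.

\sss{Proof of Theorem \ref{th:bc}}
Let $i$ be the inclusion of the part of $\cY$ over $S_0\times\{x_1\}$, and let $\cF\in\cA(S_0\times\{x_1\})$. By Proposition \ref{p:tests}(1), $i_*\cF$ is killed by the $0$-tests. So $Pi_*\cF$ is killed by all tests, and lies in $\cA(S)$. For $\cG\in\cA(S)$,
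\begin{equation*}
\Hom(Pi_*\cF[-d_1],\cG)=\Hom(\cF,i^!\cG[d_1])=\Hom(\cF,i^*\cG).
\end{equation*}
Thus $Pi_*[-d_1]$ is left adjoint to the top arrow. The same formula over $x_0$ gives the left adjoint to the bottom arrow. Both $i_*$ and $\id\to P$ commute with restriction to $x_0$. So does the map $i_*i^*\cG[-d_1]=\cG\ot i_*i^!\kk\to\cG$, which defines the adjunction. Hence the base change map is an isomorphism. \qed

\section{Conservativity and local constancy}\label{s:lc}

We first show that nearby cycles kill no nonzero object, provided it extends to complex values of the parameter. Together with base change this gives local constancy, which in turn shows that such an extension always exists.

\subsection{Conservativity of nearby cycles}

\begin{prop}\label{p:cons}
Consider a holomorphic family of twisted pointed curves over a small disc $\Delta$, with smooth connected fibers over $\Delta^\times$. Let $\wt\Delta$ be the universal cover of $\Delta^\times$, with a lift of the positive ray. If $\cF\in\cA(\wt\Delta)$ is nonzero on every fiber, then its nearby cycles along the positive ray are nonzero.
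\end{prop}

\begin{proof}
Let $t$ be the coordinate on $\Delta$. In a holomorphic chart of $\cY$, the relative nilpotent cone is a closed conic analytic set, including over $t=0$. Choose a complex analytic $\mu$-stratification adapted to $\cY_0$ and to the projections of the components of this cone. Over $\Delta^\times$, the components of the conic Lagrangian $\wt\cN$ are the conormal varieties of these projections. So $\cF$ is locally constant on the preimages of the strata, and its support is analytic.

We claim that the image of the support in $\cY$ accumulates at $\cY_0$. Let $Z^\circ$ be the connected center of $G$. By nilpotence, the support is invariant under $H^\Sigma$ and under twisting by $Z^\circ$-bundles of degree zero. Choose an unmarked section $x$ of the smooth locus, and a bundle $\mathcal E$ on the whole family. Modifications of $\mathcal E$ at $x$ give a map
\begin{equation*}
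\Gr_G\times(G/B)^\Sigma\times\Delta\to\cY/H^\Sigma.
\end{equation*}
For $t\ne0$, every bundle on $Y_t$ has a degree zero central twist that reduces to $G^{\mathrm{der}}$ on $Y_t\setminus x$, and is therefore trivial there \cite{DS}. Applying this also to $\mathcal E_t$, we see that the support meets the image of this map over each point of $\wt\Delta$. For a Schubert variety in $\Gr_G$, the points of $\wt\Delta$ over which it meets the support form an analytic set, by Remmert's proper mapping theorem. There are countably many Schubert varieties, so one of these sets is all of $\wt\Delta$. The claim follows from the compactness of that variety.

Work in a chart at a point of accumulation. Let $V$ be the closure of the image of the support, and $V_0=V\cap\cY_0$. Let $y$ be a general point of a component of $V_0$ of maximal dimension $c$. A stratum of $V\setminus V_0$ of dimension at most $c$ has closure meeting $V_0$ in dimension less than $c$, so it stays away from $y$. Near $y$, the normalization of $V$ is a disjoint union of polydiscs, on each of which $t=w^m$ for a coordinate $w$. The locus $w\ne0$ in each polydisc embeds in a single stratum.

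It follows that the part of $V$ over the positive ray is, near $y$, a disjoint union of contractible sheets on which $\cF$ is constant. The stalk of the nearby cycles at $y$ is the direct sum of the stalks of $\cF$ on these sheets.

Fix one polydisc. By the definition of $V$, the sheaf $\cF$ is nonzero on some component of the preimage of the corresponding stratum, and this component covers the stratum. So $\cF$ is nonzero on some component of the preimage of $\{w\ne0\}$. Such a component meets the lifted positive ray for all small $t$. Hence one of the summands is nonzero.
\end{proof}

\subsection{Local constancy}

\begin{theorem}\label{th:lc}
For a family of smooth connected pointed curves over a contractible manifold $S$, restriction $\cA(S)\to\cA(\{x\})$ is an equivalence for every $x\in S$.
\end{theorem}

\begin{proof}
By descent along a good cover, it suffices to treat sufficiently small open subsets $S\cong\RR^d$, and all $x\in S$. By \S\ref{sss:versal}, we may assume the family is a plumbing family whose caps are discs, each inside a much larger coordinate disc.

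{\em Step 1: the left adjoint $\ell$ of restriction is fully faithful.} On $Y_x$, the function $w=z+t_i(x)/z$ is a coordinate on a large disc around the $i$th cap. Take $t_0>0$ small. The annulus $2\le|w|\le2t_0^{-k}$ lies in $\Omega$, and is a neck with parameter $t_0$. Replace each such annulus by a neck with parameter $t_0\e(s_0)$. We get a split family over $\RR\times S$ with three properties:
\begin{itemize}
\item over $s_0=1$ it is the given family;
\item over $s_0=0$ it is locally trivial along $S$, since the varying discs lie on spheres with one special point;
\item over $x$ it is the constant curve $Y_x$, for all nonzero complex values of the neck parameter.
\end{itemize}

Let $\cF\in\cA(\{x\})$. By Lemma \ref{l:equi} and Corollary \ref{c:ext}, it extends to an object $\wt\cF$ over $\RR\times\{x\}$. Let $\cG$ be the cone of the unit $\wt\cF\to(\ell\wt\cF)|_{\RR\times\{x\}}$. By Theorem \ref{th:bc}, its restriction to each $s_0$ is the cone of the unit for the family over $\{s_0\}\times S$. This vanishes for $s_0=0$, by Lemma \ref{l:equi}. Over $s_0>0$ the object $\cG$ is constant, so it extends to $\wt\Delta$. Proposition \ref{p:cons} shows that it vanishes there too. Now take $s_0=1$.

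{\em Step 2: restriction is conservative.} Add auxiliary points to make the curves stable. Choose a second set of discs, disjoint from the first, whose parameters $y\in S_1$ are local coordinates on Teichm\"uller space. This gives a split family of curves $Y_{s,y}$ over $S\times S_1$. Since $S$ is small, there is a smooth function $y(s,s')$ on $S\times S$ with $y(s,s)=0$, such that $Y_{s',y(s,s')}$ and $Y_{s,0}$ define the same point of Teichm\"uller space.

Let $\cF\in\cA(S)$ with $\cF_x=0$. Let $\cG\in\cA(S\times S_1)$ be its image under the left adjoint of restriction to $y=0$. By Theorem \ref{th:bc} and Step 1, $\cG|_{y=0}\simeq\cF$. By Theorem \ref{th:bc} again, $\cG$ vanishes over $\{x\}\times S_1$. For fixed $s$, the family is trivial along the graph of $y(s,\cdot)$, so $\cG$ is constant there. This graph contains $(s,0)$ and meets $\{x\}\times S_1$. Hence $\cF_s=0$.

A conservative functor with a fully faithful left adjoint is an equivalence.
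\end{proof}

\section{Gluing via bubbling}\label{s:bar}

Fix a nodal degeneration, and rescale the base so that $\beta=1$. We build the bar complex from the bubbling of \cite{NY1}, and then show that it resolves $\cA(Y_1,\Sigma)$.

\subsection{The semi-cosimplicial category}

\sss{Bubbling}
At each node choose coordinates with $xy=t$, the $x$-axis being the branch through $R_-$. For $n\ge0$, put $t=(\e_0\cdots\e_n)^k$. Replace a neighborhood of the node by the $\mu_k$-quotient of the space glued from the charts
\begin{equation*}
\{u_iv_i=\e_i\},\quad0\le i\le n,\qquad v_iu_{i+1}=1,\qquad x=u_0^k,\quad y=v_n^k.
\end{equation*}
This is the twisted bubbling $\frX^{[n]}$ of \cite[\S\S2.2--2.3]{NY1}. It is local at the nodes, so they need not separate, and up to isomorphism it does not depend on the coordinates. Its central fiber $X(n)$ has a chain of $n$ bubbles $[\PP^1/\mu_k]$ at each node. Setting one $\e_i$ equal to $1$ recovers $\frX^{[n-1]}$, where $\frX^{[-1]}=X(-1)=Y_1$. Substituting $\e_i=\e(s_i)$, we regard $\frX^{[n]}$ as an admissible family over $\RR^{[n]}$.

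\sss{The diagram}
As in \cite[\S5.1]{NY1}, let $\cC$ be the category of pairs $(n,I)$ with $n\ge-1$ and $I\subset[n]$. A morphism to $(n',I')$ is an increasing injection $[n]\to[n']$ such that $I'$ contains both the image of $I$ and the complement of the image of $[n]$. It gives an embedding $\RR^I\to\RR^{I'}$ of coordinate subspaces, with the coordinates outside $[n]$ set to $1$. Restriction defines a functor on $\cC^{op}$,
\begin{equation*}
\Phi(n,I)=\cA(\frX^{[n]}|_{\RR^I}).
\end{equation*}

Restriction from $\Phi(n,I)$ to any point of $\RR^I_{>0}$ is an equivalence. Indeed, Corollary \ref{c:ext} reduces us to the family over $\RR_{>0}^I$. If $I\neq[n]$, this family is trivialized by rescaling the $u_i,v_i$, and Lemma \ref{l:equi} applies. If $I=[n]$, it is smooth, and Theorem \ref{th:lc} applies.

Let $\Delta_{inj,+}$ be the category of finite ordered sets and increasing injections. The functor $\cC\to\Delta_{inj,+}^{op}$ given by $(n,I)\mapsto[n]\setminus I$ is a cocartesian fibration whose fibers have initial objects. So it is the localization at the morphisms in the fibers. We have just seen that $\Phi$ inverts these. Hence $\Phi$ defines an augmented semi-cosimplicial category
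\begin{equation*}
\cA^\bullet,\qquad\cA^n=\cA(X(n)),\quad n\ge-1.
\end{equation*}
Its arrows preserve limits and colimits, and by Corollary \ref{c:ext} they are nearby cycles. In the setting of \cite{NY1} it is the diagram $\mathcal S^{\bullet,\eta}$ constructed there: the arrows are the same, and are related by the same base change maps.

\subsection{Hecke actions}\label{ss:Hecke}

We follow \cite[\S6]{NY1}, checking the points at which the level and the coefficients enter.

\sss{Cutting at a node}
On the circle that replaces a node in \S\ref{ss:gerbe}, the bundle is classified by a map to $\BB T$. Integrating $\kappa$ over this circle gives a map $\BB T\to K(\kk^\times,3)$. Since $H^3(\BB T,\kk^\times)=0$, we may fix a null-homotopy of it, and we use the same one at every node. Integration over a piece of the curve cut out by nodes then gives a gerbe on its moduli of rigidified bundles, equivariant for changes of rigidification. The gerbe of the whole curve is the product of these, because fundamental chains add. Under \S\ref{sss:type} they become the gerbes of the coarse pointed curves, since the surfaces differ by discs carrying fixed bundles.

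Let $\cT$ be the convolution category of local systems on $H$. Suppose $M_1,M_2$ are smooth stacks with $H$-actions, and $\Lambda_1,\Lambda_2$ are closed conic Lagrangians pulled back from the quotients. By \cite[Lemma A.4.3]{NY1},
\begin{equation}\label{kunneth}
\Sh_{\Lambda_1}(M_1)\ot_\cT\Sh_{\Lambda_2}(M_2)\simeq\Sh_{\Lambda_1\times^H\Lambda_2}(M_1\times^HM_2).
\end{equation}
The proof is by smooth descent from the K\"unneth formula on manifolds, which holds over any $\kk$ \cite{Zh}. Using charts on which the gerbes are trivial, it applies to twisted sheaves. The functor is external product followed by averaging over $H$. So it is defined in families and commutes with restriction.

\sss{The bar complex}
Let $\cH^\bub$ be the automorphic category of a bubble rigidified at $0$ and $\infty$, and let $\cM=\cA(\wt Y,\Sigma\cup R_-\cup R_+)$. For $I\ne[n]$, cut $\frX^{[n]}|_{\RR^I}$ at the nodes indexed by $[n]\setminus I$. The pieces are families of chains of bubbles, and one family consisting of $\wt Y$ with chains attached at $R_\pm$.

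By \eqref{kunneth}, the automorphic categories of the chains define a monoidal functor to $\cT$-bimodules, on the category of finite intervals and endpoint-preserving injections under concatenation. Such a functor is a non-counital coalgebra structure on $\cH^\bub$. In the same way, the remaining piece makes $\cM$ a bicomodule over $(\cH^\bub)^{\ot R}$. Regluing identifies $\cA^{\bullet\ge0}$ with the cyclic cobar complex
\begin{equation}\label{bar}
\cA^n\simeq\cM\ot_{\cT^{\ot R}\ot\cT^{\ot R}}(\underbrace{\cH^\bub\ot_\cT\cdots\ot_\cT\cH^\bub}_n)^{\ot R}.
\end{equation}
This is the construction of \cite[\S\S6.1--6.2]{NY1}, with the two modules there replaced by one bimodule. The category $\cT$ is rigid, so left adjoints are $\cT$-linear. Passing to them, $\cH^\bub$ becomes a non-unital algebra, $\cM$ a bimodule, and \eqref{bar} the Hochschild complex relative to $\cT^{\ot R}$.

The rigidified bundles on a bubble that are pulled back from $\BB\mu_k$ form an open substack isomorphic to $H$, on which the gerbe is trivial. Let $e\in\cH^\bub$ be the extension by zero of the unit of $\cT$. Write $\star_0$ and $\star_\infty$ for the two Hecke actions on $\cH^\bub$.

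\begin{prop}\label{p:Hecke}
\begin{enumerate}
\item The object $e$ is a unit for $\cH^\bub$ and for its actions on $\cM$.
\item The functors $h\mapsto e\star_\infty h$ and $h\mapsto e\star_0h$ are monoidal equivalences $\cH\simeq\cH^\bub$ and $\cH^{op}\simeq\cH^\bub$. They identify the bubbling actions at $R_-$ and at $R_+$, respectively, with the Hecke actions.
\end{enumerate}
We define $\sigma:\cH\simeq\cH^{op}$ by $e\star_\infty h\simeq e\star_0\sigma(h)$.
\end{prop}

\begin{proof}
(1) Consider the family in which one bubble appears at a marked point. Contracting the bubble embeds the constant family of moduli stacks as an open substack of $\cY$. Nearby cycles of a constant family of sheaves are trivial there. So the coaction, followed by restriction to $H$ in the bubble factor, is the identity. By adjunction $e$ acts as the identity. This makes the algebra and its modules unital, by \cite[\S5.4.3]{HA}.

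(2) We suppress shifts. Let $\Delta(w)$ and $\nabla(w)$ be the $!$- and $*$-extensions of the universal local system on the Iwahori double coset of $w$. Both families are multiplicative when lengths add. For a simple reflection $s$, the stalks of $\Delta(s)\star\nabla(s)$ on the open cell vanish. They are the cohomology of a local system on $\CC^\times$, with compact supports at one end only. On the closed cell one gets the unit tensored with $\Gamma_c(\CC,\kk)$. The same holds in the other order, for any ring and gerbe. So $\nabla(w)$ is invertible, with inverse $\Delta(w^{-1})$.

The strata of the moduli of the bubble are also indexed by the extended affine Weyl group. Let $e_w$ be the extension by zero of the universal local system on the stratum of $w$; these generate $\cH^\bub$. If $ws>w$, the strata of $w$ and $ws$ meet the fibers of a $\PP^1$-fibration in a line and a point. So $e_{ws}\star_\infty\Delta(s)\simeq e_w$, and by induction $e\star_\infty\nabla(w)\simeq e_w$. Thus $e\star_\infty-$ takes compact generators to compact generators. By invertibility, it is fully faithful if the maps $\Hom(1,\nabla(w))\to\Hom(e,e_w)$ are isomorphisms. Both sides are $\kk[\pi_1H]$ for $w=1$, and zero otherwise.

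Hecke operators at a marked section preserve $\cA(S)$. It suffices to check this for elements of length at most one, which act through fiber bundles that are proper modulo the noncompact part of $H$. The usual estimates show that a covector of the result comes from a covector of the input with the same Higgs field away from the section, and that the two are equal in $T^*S$ if this field vanishes. Hecke operators commute with restriction. They also commute with its left adjoint, since $\cH$ is generated by invertible objects.

So $\star_\infty$ acts on $\cH^\bub$ by left $\cH^\bub$-module endofunctors. By (1), this makes $e\star_\infty-$ monoidal. Likewise, the action map $\cM\ot_{\cH^\bub}\cH^\bub\isom\cM$ at a point of $R_-$ intertwines $\star_\infty$ with the Hecke action at that point. The argument for $\star_0$ and $R_+$ is symmetric.
\end{proof}

\subsection{Proof of the main result}

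By Proposition \ref{p:Hecke}, the colimit of $\cA^{\bullet\ge0}$ along left adjoints is the Hochschild homology of $\cH^{\ot R}$ with coefficients in $\cM$. The augmentation defines $\alpha=\alpha_1$.

\begin{theorem}\label{th:main}
The functor $\alpha:\cM\ot_{\cH^{\ot R}\ot(\cH^{\ot R})^{op}}\cH^{\ot R}\to\cA(Y_1,\Sigma)$ is an equivalence of $\cH^{\ot\Sigma}$-modules.
\end{theorem}

\begin{proof}
The source is $\lim_{n\ge0}\cA^n$, and $\alpha$ is left adjoint to the restriction functor $\Psi:\cA^{-1}\to\lim\cA^n$. Since $\Psi$ is $\cH^{\ot\Sigma}$-linear, it suffices to show that it is an equivalence. We use the descent argument of \cite[\S4.7.5]{HA}.

Adjoining a new first vertex gives a shifted diagram $\cA^{\bullet+1}$, augmented by $\cA^0$, and a map $d:\cA^\bullet\to\cA^{\bullet+1}$. Let $a_n:\cA^n\to\cA^{-1}$ and $a_n':\cA^{n+1}\to\cA^0$ be the left adjoints of the augmentations. We claim that the base change map is an isomorphism
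\begin{equation}\label{BC}
a_n'\circ d\isom d\circ a_n.
\end{equation}

The square in question is the square of restrictions for $\frX^{[n+1]}$ over $\RR^{\{0\}}\times\RR^{\{1,\ldots,n+1\}}$, with $x_0=0$ and $x_1=0$. Shrinking the base around the origin does not change it. By \S\ref{sss:versal}, the family is then a plumbing family. Its necks have parameters $c(t)\e(s_i)$, and its discs have parameters $b(t)$. Here $b$ and $c$ are holomorphic functions depending on the cap, and $c(0)\ne0$.

Replace $b(t),c(t)$ by $b(yt),c(yt)$, with a new parameter $y\in(-1,2)$. At three corners of the square we have $t=0$, so the family does not depend on $y$. At the fourth corner, restriction to any value of $y$ is an equivalence by Corollary \ref{c:ext} and Theorem \ref{th:lc}. Hence the squares for $y=1$ and $y=0$ are equivalent. For $y=0$ the family is split, and Theorem \ref{th:bc} gives \eqref{BC}.

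Let $\alpha'$ and $\Psi'$ be the adjoint functors for the shifted diagram. They are equivalences, because the shift of a simplicial object is split, and the Hochschild complex is simplicial by unitality. We have $\alpha(\cF_\bullet)=\colim_na_n\cF_n$, and similarly for $\alpha'$. Since $d$ preserves colimits, \eqref{BC} gives $\alpha'\circ d\isom d\circ\alpha$. Thus $d$ carries the unit and counit of $(\alpha,\Psi)$ to those of $(\alpha',\Psi')$, which are isomorphisms.

It remains to see that $d$ is conservative. On $\cA^n$, for $n\ge0$, it has a left inverse by unitality. On $\cA^{-1}$ it is nearby cycles for $\frX^{[0]}$. By Theorem \ref{th:lc}, a nonzero object of $\cA^{-1}$ extends over the universal cover of the punctured disc and is nonzero on every fiber. Proposition \ref{p:cons} completes the proof.
\end{proof}

\appendix

\section{Sheaves with parameters}

This appendix collects the facts about sheaves used in \S\ref{s:cone} and \S\ref{s:bc}. On infinite-dimensional spaces, sheaves satisfy \v Cech descent and are not hypercompleted. A limit of bounded below sheaves is hypercomplete, so it vanishes if its stalks do. On manifolds we use the results of \cite{KS} for unbounded complexes, as justified in \cite{RS}. All statements apply to twisted sheaves, since gerbes with discrete band are locally trivial and homotopy invariant.

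\subsection{Convex parameters}

\begin{lemma}\label{l:convex}
Let $V$ be a nonempty convex subset of a Banach space, $X$ a topological space, and $p:X\times V\to X$ the projection.
\begin{enumerate}
\item The functor $p^*$ preserves limits and commutes with pushforward in $X$.
\item If $V$ is compact, then $\Sh(X\times V)\simeq\Sh(V)\ot\Sh(X)$ is the category of sheaves on $V$ with values in $\Sh(X)$, and $p_*=\Gamma(V,-)\ot\id$. In particular, $p_*$ preserves colimits and commutes with pullback in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) holds for every compact Hausdorff $V$, by \cite[\S7.3]{HTT}. Applied to an interval, it shows that the sections of $p^*\cF$ over $U\times V'$ are homotopy invariant in $V'$. So they equal $\cF(U)$ for every nonempty convex open $V'\subset V$. These products form a basis closed under finite intersections, and (1) follows.
\end{proof}

\begin{lemma}\label{l:param}
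Let $Q$ be compact and convex, $W$ a manifold, and $p:W\times Q\to W$ the projection. Let $h:W\times Q\to\cY$ be a family of submersions $h_a$, continuous in $a$ for the $C^1$-topology in local charts. Then $\ssupp(p_*h^*\cF)\subset\bigcup_{a\in Q}h_a^*\ssupp(\cF)$.
\end{lemma}

\begin{proof}
Shrink $W$, and use Mayer--Vietoris for a finite cover of $Q$ by small compact convex sets. We may then assume $h$ lands in a chart $M$ on which the gerbe is trivial.

Let $\cK=(p,h)_*\kk\in\Sh(W\times M)$. This is the pushforward along $Q$ of a bounded below sheaf whose restriction to each $a$ is the constant sheaf on the graph of $h_a$. The union $\Lambda$ of the conormals of these graphs is closed. A covector outside $\Lambda$ is excluded from their singular supports by the vanishing of cohomology on a family of compact pairs independent of $a$ \cite[Propositions 5.1.1, 5.2.1]{KS}. By proper base change the same vanishing holds for $\cK$. So $\ssupp(\cK)\subset\Lambda$.

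By the projection formula, $p_*h^*\cF$ is the transform of $\cF$ with kernel $\cK$. The tensor product is non-characteristic because the $h_a$ are submersions, and the pushforward is proper. Now apply \cite[Propositions 5.4.4, 5.4.14]{KS}.
\end{proof}

\subsection{Propagation}

The first lemma is a form of the cone criterion of \cite[\S5.1]{KS}. Our sign convention is that $\kk_{[0,\infty)}$ has nonnegative covectors.

\begin{lemma}\label{l:cone}
\begin{enumerate}
\item Let $\gamma$ be a closed convex cone in a finite-dimensional vector space, and $\rho$ a linear form positive on $\gamma\setminus0$. Let $\cG$ be a sheaf near $\gamma\cap\{\rho\le r\}$. Suppose each nonzero covector of $\ssupp(\cG)$ over this set is positive somewhere on $\gamma$. Then $\Gamma_c(\gamma\cap\{\rho<r\},\cG)=0$.
\item Let $\cG$ be a sheaf on $M\times(-r_0,r_0)$, with $\pm d\rho\notin\ssupp(\cG)$ for the last coordinate $\rho$. Suppose $\Gamma_c(\{m\}\times[0,r),\cG)=0$ for all $m$ and $0<r<r_0$. Then every $\xi\in\ssupp(\cG|_{\rho=0})$ has a lift $\xi+c\,d\rho\in\ssupp(\cG)$ with $c\ge0$.
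\end{enumerate}
\end{lemma}

\begin{proof}
(1) The covectors of $\kk_\gamma$ are nonnegative on $\gamma$. So the tensor product $\cG\ot\kk_\gamma$ is non-characteristic, and its singular support omits $-d\rho$. Its pushforward under $\rho$ has only nonnegative covectors, and vanishes on the negative axis. By the microlocal Morse lemma, its sections on $(-\infty,r]$ restrict isomorphically to the stalk at $r$.

(2) Let $\cG'$ be the $!$-pushforward of $\cG\ot\kk_{\{0<\rho<r\}}$ along $\rho$. It is a sheaf in the variables $(m,r)$. By hypothesis $\cG'[1]\simeq\cG|_{\rho=0}\boxtimes\kk$, so $\xi+0\,dr\in\ssupp(\cG')$. The nonzero covectors of $\kk_{\{0<\rho<r\}}$ are the positive multiples of $-d\rho$ at $\rho=0$, and of $d\rho-dr$ at $\rho=r$. The latter cannot contribute to a covector without $dr$-component. So the estimates for tensor product and proper pushforward give a lift $\xi+c\,d\rho\in\ssupp(\cG)$, with $c\ge0$, over some $\rho\in[0,r]$. Since $c$ is bounded, we may let $r\to0$.
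\end{proof}

\begin{lemma}\label{l:half}
Let $s$ be a coordinate on a manifold $M$. Let $\Lambda\subset T^*M$ be closed and conic, with $\pm ds\notin\Lambda$, and suppose it meets each line $\xi+\RR\,ds$ in a convex set. Suppose $\ssupp(\cF)\subset\Lambda$ over $s\ne0$, and that $\Lambda$ contains the zero section. The following are equivalent:
\begin{enumerate}
\item $\ssupp(\cF)\subset\Lambda$;
\item $\pm ds\notin\ssupp(\cF)$;
\item $\cF|_{s=0}$ maps isomorphically to the nearby cycles from each side.
\end{enumerate}
\end{lemma}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) follow from the definitions. Let $j_\pm$ be the inclusions of the two open sides. Under (3), $\cF$ is an extension of $j_{+*}j_+^*\cF$ by $j_{-!}j_-^*\cF$. Since $\pm ds\notin\Lambda$, both have singular support in $\Lambda+\RR_{\ge0}\,ds$, by \cite[Theorem 6.3.1]{KS}. Symmetrically, $\ssupp(\cF)\subset\Lambda+\RR_{\le0}\,ds$. By convexity these two sets intersect in $\Lambda$.
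\end{proof}

\end{document}
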